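\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\numberwithin{equation}{section}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sign}{sign}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\begin{document}

\title{An HI space which embeds into no HI space with a basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Pe\l czy\'nski asked whether every separable hereditarily indecomposable (HI) Banach space embeds into an HI space with a Schauder basis. We show that the answer is negative. There is a separable HI space $\X$ such that every superspace of $\X$ with the bounded compact approximation property contains $\ell_1$. We also answer a question of W. B. Johnson by proving that the subspaces of $c_0$ and their duals, $\ell_1$ among them, have no singular extension.
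\end{abstract}

\maketitle

\section{Introduction}

Every separable Banach space embeds into a space with a Schauder basis, and it is natural to ask which of its properties the superspace can retain. By M. Zippin's theorem \cite{Z}, reflexivity and separability of the dual can both be retained. One can also impose a great deal of rigidity on the superspace. Separable reflexive spaces embed into reflexive indecomposable spaces \cite{AR}, and separable uniformly convex spaces embed into $\mc L_\infty$ spaces with the scalar-plus-compact property \cite{AFH}.

Pe\l czy\'nski raised two questions of this kind for the hereditarily indecomposable (HI) spaces of W. T. Gowers and B. Maurey \cite{GM}. The first asks whether every HI space has infinite codimension in another HI space. J. M. F. Castillo, V. Ferenczi and M. Gonz\'alez \cite{CFG} found such an HI extension for Ferenczi's uniformly convex space. S. A. Argyros, A. Manoussakis and P. Motakis \cite{AMM} found one for the standard HI spaces defined by norming sets. The second question (\cite[Problem 3.3]{P}, \cite[Problem 2]{AMM}) asks whether every separable HI space embeds into an HI space with a Schauder basis. Our main result settles the second question.

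\begin{theorem}\label{main}
There exists a separable HI space $\X$ with the following property. If a Banach space $Y$ has the bounded compact approximation property and contains an isomorphic copy of $\X$, then $Y$ contains $\ell_1$. In particular $\X$ does not embed into any HI space with a Schauder basis.
\end{theorem}

Recall that $Y$ has the bounded compact approximation property if its identity can be approximated, uniformly on compact sets, by compact operators whose norms have a common bound. This is weaker than the bounded approximation property. Theorem \ref{main} also shows that Zippin's theorem has no analogue for spaces not containing $\ell_1$ (see \cite{Do} for this circle of questions). It further shows that no HI extension of $\X$ can be defined by a norming subset of $c_{00}(\N)$ closed under restrictions to intervals, as the extensions in \cite{AMM} are.

A superspace $Y$ of $X$ is a \emph{singular extension} of $X$ if $\dim Y/X=\infty$ and the quotient map is strictly singular. The HI extensions of an HI space are exactly its singular extensions. Singular extensions exist for $\ell_p$, $1<p<\infty$ \cite{KP}, and for $C[0,1]$ \cite{CCKY}. W. B. Johnson asked whether $c_0$ is the only infinite dimensional separable space without one \cite[Problem 3]{AMM}. Our second result answers this.

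\begin{theorem}\label{second}
If $E$ is a closed subspace of $c_0$, then neither $E$ nor $E^*$ has a singular extension. In particular $\ell_1$ has no singular extension.
\end{theorem}

The assertion about $E$ follows quickly from Sobczyk's theorem. The substantial part concerns $E^*$.

We now describe the space $\X$. It is obtained from a convex symmetric subset $W$ of a space $C(K)$ by the HI interpolation of Argyros and V. Felouzis \cite{AF}, which builds on \cite{DFJP}. The compact space $K$ is an infinite product. The free group on two generators acts on each factor and preserves its Haar measure. Let $\Sigma$ consist of the two generators and their inverses. For each coordinate $j\ge2$, the set $W$ contains vectors $e_v^n$ and $x^n_{v,s}$, where $v\in K$, $s\in\Sigma$ and $n\ge j$. They have the following properties, in which $s$ acts on the $j$-th coordinate of $v$.
\begin{enumerate}[label=(\roman*),leftmargin=24pt]
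\item $\sum_{s\in\Sigma}x^n_{v,s}=e^j_v-e^n_v$, and $x^n_{v,s}$ is close to $-x^n_{sv,s^{-1}}$.
\item The set $\{e^j_v:v\in K\}$ is compact and $e^j_v(v)=1$.
\item On average over $v$, the vectors $e^n_v$ tend weakly to zero as $n\to\infty$.
\end{enumerate}
Let $S$ be a compact operator which almost fixes the vectors $e^j_v$. For large $n$ it almost annihilates most of the vectors $e^n_v$. Summation by parts then shows that, on average, $Sx^n_{v,s}$ separates the points $v$ and $sv$. The actions on different coordinates commute, so these separations occur along all directions of an infinite cube. By Rosenthal's theorem \cite{R} this cannot happen in a space without $\ell_1$. To prove that $\X$ is HI we show, through two estimates for $W$, that the inclusion of $\X$ into $C(K)$ is strictly singular.

Several ingredients have a history. Testing finite rank operators by averaged traces goes back to P. Enflo \cite{E}. The action on the torus that we use is the one behind the expanders of G. A. Margulis \cite{M}, and the count \eqref{count} is familiar from their analysis \cite[Section 8]{HLW}. Bounded flows with constant divergence are a standard expression of nonamenability \cite{BW}. The elements of $W$ are Lipschitz for a metric built from the orbits of the actions. A recent failure of the bounded approximation property in a metric setting is \cite{O}, which we do not use. The proof of Theorem \ref{second} borrows the method of stabilizers from the theory of liftings for $\mc P(\N)/\mathrm{Fin}$; see \cite{Fa}.

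Section \ref{sflow} introduces the functions on the torus from which $W$ is made, and Section \ref{sdef} defines $\X$. Sections \ref{sest} and \ref{shi} show that $\X$ is HI. The proof of Theorem \ref{main} is completed in Section \ref{ssuper}, and Theorem \ref{second} is proved in Section \ref{ssing}. The last section contains remarks and problems. All Banach spaces are real, and our terminology is that of \cite{LT}.

\section{A flow on the punctured plane}\label{sflow}

Let $\F$ be the free group on $a,b$, let $\Sigma=\{a,a^{-1},b,b^{-1}\}$, and let $\ell(\gamma)$ be the word length of $\gamma\in\F$. The formulas
\[
a(t_1,t_2)=(t_1+2t_2,t_2),\qquad b(t_1,t_2)=(t_1,t_2+2t_1)
\]
define a linear action of $\F$ on $\R^2$. They also define an action on $\T^2=\R^2/\mathbb Z^2$ by automorphisms, which preserve the Haar measure.

We put $|(t_1,t_2)|=|t_1|+|t_2|$. For $z\in\T^2$ we let $|z|$ be the least norm of a representative of $z$. In both settings $|z|/3\le|sz|\le3|z|$ for $s\in\Sigma$. A point $z\in\T^2$ with $|z|<1/2$ has a unique representative of norm less than $1/2$, and we identify it with that representative.

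\begin{lemma}\label{flow}
For every $j\in\N$ there are continuous functions $\varphi_{j,s}:\R^2\setminus\{0\}\to[-1,1]$, $s\in\Sigma$, which are constant on rays from the origin and satisfy
\[
\sum_{s\in\Sigma}\varphi_{j,s}(z)=1\qquad\text{and}\qquad|\varphi_{j,s}(z)+\varphi_{j,s^{-1}}(sz)|\le 1/j .
\]
\end{lemma}

\begin{proof}
Let $z=(t_1,t_2)\ne0$. The sign of $|a^{\pm1}z|-|z|$ is that of $t_2^2\pm t_1t_2$. These two signs add up to $2$, $1$ or $0$ according as $|t_2|$ is greater than, equal to or less than $|t_1|$. The same holds for $b$ with $t_1$ and $t_2$ interchanged. Hence
\begin{equation}\label{count}
\sum_{s\in\Sigma}\sign(|sz|-|z|)=2 .
\end{equation}
The functions $\psi^n_s(z)=\frac12\tanh\big(n\log(|sz|/|z|)\big)$ are continuous and constant on rays, and $\psi^n_{s^{-1}}(sz)=-\psi^n_s(z)$. By \eqref{count}, $\sum_s\psi_s^n\to1$ pointwise and boundedly on the unit circle, hence weakly in the space of continuous functions on the circle. Mazur's theorem gives a convex combination $(\psi_s)_s$ of the families $(\psi^n_s)_s$ such that $|1-\sum_s\psi_s|\le1/j$. Take $\varphi_{j,s}=\psi_s+\frac14(1-\sum_{t\in\Sigma}\psi_t)$.
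\end{proof}

For $n\ge2$ let $\chi_n:[0,\infty)\to[0,1]$ be the continuous function which equals $1$ on $[0,9^{-n}]$, vanishes on $[3^{-n},\infty)$, and is affine in $\log t$ in between. Then $\chi_{n+1}\le\chi_n$ and
\begin{equation}\label{slow}
|\chi_n(t)-\chi_n(t')|\le n^{-1}|\log_3(t/t')|\qquad(t,t'>0).
\end{equation}
For $n\ge j\ge2$ and $s\in\Sigma$ we define continuous functions from $\T^2$ to $[-1,1]$ by
\[
H^n(z)=\chi_n(|z|),\qquad H^n_{j,s}(z)=\big(H^j(z)-H^n(z)\big)\varphi_{j,s}(z).
\]
The second function is understood to be zero if $z=0$ or $|z|\ge1/2$. All of them vanish for $|z|\ge1/9$. We set
\[
\mc H_j=\{H^n,\ H^n_{j,s}: n\ge j,\ s\in\Sigma\}.
\]
If $|z|\le1/9$ or $|sz|\le1/9$, then $s$ maps the representative of $z$ to that of $sz$. So Lemma \ref{flow} and \eqref{slow} yield
\begin{equation}\label{Hid}
\sum_{s\in\Sigma}H^n_{j,s}=H^j-H^n,\qquad |H^n_{j,s}(z)+H^n_{j,s^{-1}}(sz)|\le3/j\quad(z\in\T^2).
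\end{equation}

For a real sequence $(c_k)$ we write $\var_kc_k=\sum_k|c_{k+1}-c_k|$. Passing to a subsequence does not increase the variation. For sequences in $[-1,1]$, the variation of a product is at most the sum of the variations of the factors.

\begin{lemma}\label{torus}
Fix $j\ge2$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=24pt]
\item For every $\e>0$ there is $\delta\in(0,1/2]$ such that $|H(z+y)-H(z)|\le\e$ whenever $H\in\mc H_j$ and $y,z\in\T^2$ satisfy $|y|\le\delta|z|$.
\item Every sequence $y_k\to0$ in $\T^2$ has a subsequence along which $\var_kH(z+y_k)\le14$ for all $z\in\T^2$ and all $H\in\mc H_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $|z|\ge1/4$, both values are zero. Otherwise we may compute in $\R^2$. The assertion then follows from \eqref{slow} and the uniform continuity of the four functions $\varphi_{j,s}$ on the circle.

(b) We may assume that $0<|y_k|<1/2$. Let $\delta_k$ be given by (a) for $\e=2^{-k}$. Pass to a subsequence such that $|y_{k+1}|\le\delta_k|y_k|$ and each of the four sequences $(\varphi_{j,s}(y_k))_k$ is monotone. Then $\var_kH(y_k)\le4$ for all $H\in\mc H_j$, which settles the case $z=0$.

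For $z\neq0$ let $k_0$ be the number of indices $k$ with $|y_k|\ge|z|$. If $k<k_0$, then $|z|\le\delta_k|y_k|$, so $|H(z+y_k)-H(y_k)|\le2^{-k}$. If $k>k_0+1$, then $|y_k|\le\delta_{k-1}|z|$, so $|H(z+y_k)-H(z)|\le2^{-k+1}$. These two ranges contribute at most $6$ and $2$ to the variation. There remain at most three differences, each at most $2$.
\end{proof}

\section{The definition of the space $\X$}\label{sdef}

\subsection{The compact space $K$}
Put $R_i=2^{i+1}$ for $i\ge1$, so that $\sum_i1/R_i=1/2$. Since $\F$ is residually finite, there is a homomorphism of $\F$ onto a finite group $G_i$ which is injective on the words of length at most $3R_i$. Let $\F$ act on $G_i$ by left translation and on $K_i=\T^2\times G_i$ diagonally. We set
\[
K=\prod_{i=1}^\infty K_i
\]
and let $\mu$ be the product of the Haar probability measures.

Let $u,v\in K$ have coordinates $u_i=(\xi_i,p_i)$ and $v_i=(\zeta_i,q_i)$. Let $\gamma_i(u,v)$ be a shortest word $\gamma$ with $\gamma p_i=q_i$, chosen as a function of $(p_i,q_i)$ only. By the choice of $G_i$, any word of length at most $3R_i$ which sends $p_i$ to $q_i$ equals $\gamma_i(u,v)$. We define
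\begin{gather*}
L_i(u,v)=\frac{\ell(\gamma_i(u,v))}{R_i},\qquad z_i(u,v)=\gamma_i(u,v)\xi_i-\zeta_i\in\T^2,\\
D_i(u,v)=\min\Big\{\frac{\ell(\gamma)}{R_i}:\gamma u_i=v_i\Big\},\qquad D_\infty(u,v)=\sum_{i=1}^\infty D_i(u,v),
\end{gather*}
where $\min\emptyset=\infty$. Each $L_i$ is a locally constant pseudometric and each $z_i$ is continuous. For $j\le\infty$, $D_j$ is a lower semicontinuous pseudometric with values in $[0,\infty]$. Hence the balls
\[
B_j(v,r)=\{u\in K:D_j(u,v)\le r\}
\]
are compact. Topological terms will always refer to the product topology of $K$.

We have $L_i\le D_i$, with equality at $(u,v)$ if $z_i(u,v)=0$. The uniqueness of short words gives
\begin{align}
z_i(u',v)&=z_i(u,v)&&\text{if }L_i(u,v)\le1\text{ and }D_i(u,u')\le2,\label{zu}\\
z_i(u,v')&=s\,z_i(u,v)&&\text{if }L_i(u,v)\le2\text{ and }v'_i=sv_i,\ s\in\Sigma.\label{zv}
\end{align}
Indeed, in the first case $u'_i=\gamma u_i$ with $\ell(\gamma)\le2R_i$, so $\gamma_i(u',v)=\gamma_i(u,v)\gamma^{-1}$. In the second case $\gamma_i(u,v')=s\gamma_i(u,v)$.

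\subsection{The set $W$}
For $2\le j<\infty$, $v\in K$ and $H\in C(\T^2)$ we put
\begin{equation}\label{atom}
\begin{gathered}
\rho_j(u,v)=\Big(1-\sum_{i\le j}L_i(u,v)\Big)^+,\\
f_{j,v}[H](u)=\rho_j(u,v)\cdot\chi_j\Big(\max_{i<j}|z_i(u,v)|\Big)\cdot H\big(z_j(u,v)\big).
\end{gathered}
\end{equation}
This expression is jointly continuous in $(u,v)$ and involves only the first $j$ coordinates.

\begin{definition}
A function $f_{j,v}[H]$ with $H\in\mc H_j$ is called an atom of level $j$ and centre $v$. We denote by $W$ the set of all finite absolutely convex combinations of atoms. For $n\ge j\geq 2$ and $s\in\Sigma$ we write
\[
e^n_{j,v}=f_{j,v}[H^n],\qquad x^n_{j,v,s}=f_{j,v}[H^n_{j,s}].
\]
\end{definition}

Clearly $W\subset B_{C(K)}$.

\begin{lemma}\label{atoms}
Let $n\ge j\ge2$, $v\in K$ and $s\in\Sigma$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=24pt]
\item $\sum_{t\in\Sigma}x^n_{j,v,t}=e^j_{j,v}-e^n_{j,v}$.
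\item If $v'$ is obtained from $v$ by replacing $v_j$ with $sv_j$, then
\[
\|x^n_{j,v,s}+x^n_{j,v',s^{-1}}\|_\infty\le4/j.
\]
\item If $D_i(u,v)\le1/R_i$ for all $i$, then $e^j_{j,v}(u)\ge1/2$.
\item $e^n_{j,v}\ge0$ and $\lim_n\sup_{u\in K}\int_Ke^n_{j,v}(u)\,d\mu(v)=0$.
\item $|w(u)-w(u')|\le D_\infty(u,u')$ for all $w\in W$ and $u,u'\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{Hid}.

For (b) it suffices to consider points $u$ at which $\rho_j(u,v)$ or $\rho_j(u,v')$ is nonzero. There $L_j(u,v)\le2$, so $z_j(u,v')=sz_j(u,v)$ by \eqref{zv}. The middle factors in \eqref{atom} coincide, and the first factors differ by at most $1/R_j\le1/j$. Now use \eqref{Hid}.

In (c), \eqref{zu} gives $z_i(u,v)=z_i(v,v)=0$ for all $i$. Moreover $\sum_iL_i(u,v)\le1/2$.

For (d), note that for fixed $u$ the point $z_j(u,v)$ is uniformly distributed on $\T^2$. So the integral is at most $\int_{\T^2}H^n$, which tends to zero.

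For (e) we may assume that $w=f_{j,v}[H]$ is an atom, that $D_\infty(u,u')\le2$, and that $\rho_j(u,v)>0$. By \eqref{zu} the last two factors in \eqref{atom} are the same at $u$ and $u'$. The first factors differ by at most $\sum_iL_i(u,u')\le D_\infty(u,u')$.
\end{proof}

\subsection{The HI interpolation}
The only result we need from the theory of HI spaces is the following.

\begin{theorem}[{Argyros--Felouzis \cite[Theorem 6.2]{AF}}]\label{AF}
Let $(X_n,\|\cdot\|_n)_{n\geq1}$ be separable Banach spaces. There is a Banach space $\widetilde X$ which has $(X_n)_n$, with the given norms, as a bimonotone Schauder decomposition, and in which every normalized block sequence with respect to this decomposition spans an HI space.
\end{theorem}

We apply this to $X_n=(C(K),\|\cdot\|_n)$, where $\|\cdot\|_n$ is the Minkowski functional of
\[
W_n=2^nW+8^{-n}B_{C(K)} .
\]

\begin{definition}
The space $\X$ consists of all $x\in C(K)$ such that $(x,x,\dots)\in\widetilde X$. Its norm is $\|x\|=\|(x,x,\dots)\|_{\widetilde X}$.
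\end{definition}

Thus $\X$ is identified with a closed subspace of the separable space $\widetilde X$. We have
\[
\sup_n\|x\|_n\le\|x\|\le\sum_n\|x\|_n,
\]
and $x\in\X$ whenever the sum is finite. In particular $\|x\|_\infty\le3\|x\|$. For $w\in W$ we have $\|w\|_n\le2^{-n}$, so $W\subset B_\X$. The space $\X$ is infinite dimensional, since the bounded sequence $(e^n_{2,v})_n$ converges pointwise to a discontinuous function.

Let $P_N$ be the projection of $\widetilde X$ onto the first $N$ summands. Then
\begin{equation}\label{PN}
\|P_Nx\|\le N8^N\|x\|_\infty\quad(x\in\X),\qquad\|w-P_Nw\|\le2^{-N}\quad(w\in W).
\end{equation}

\begin{lemma}\label{transfer}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=24pt]
\item For every $\e>0$ there is $\delta>0$ such that $\|w-w'\|\le\e$ whenever $w,w'\in W$ and $\|w-w'\|_\infty\le\delta$.
\item If $S$ is a compact operator from $\X$ into a Banach space and $j\ge2$, then
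\[
\lim_n\int_K\|Se^n_{j,v}\|\,d\mu(v)=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{PN}. It implies that $e^n_{j,v}$ and $x^n_{j,v,s}$ depend continuously on $v$ in the norm of $\X$.

For (b), let $x^*\in B_{\X^*}$ and extend it to $\widetilde X$ with the same norm. By \eqref{PN}, the functional $x^*\circ P_N$ is represented on $\X$ by a measure on $K$, and it differs from $x^*$ by at most $2^{-N}$ on $W$. Lemma \ref{atoms}(d) and Fubini's theorem now show that $\int|x^*(e^n_{j,v})|\,d\mu(v)\to0$. Since $S^*$ is compact, for every $\e>0$ there are $x_1^*,\dots,x_r^*\in\X^*$ such that $\|Sx\|\le\e\|x\|+\sum_{l\le r}|x_l^*(x)|$ for all $x\in\X$. This gives (b).
\end{proof}

\section{Two estimates for the set $W$}\label{sest}

We first locate the points at which a sequence of atoms can fail to be equicontinuous.

\begin{lemma}\label{local}
Let $f_k$ be an atom of level $j_k$ and centre $v^k$. Assume that $j_k\to j\in\{2,3,\dots,\infty\}$, that $v^k\to v$, and that $u^k\to u$ in $K$.
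\begin{enumerate}[label=\textup{(\alph*)},leftmargin=24pt]
\item If $j=\infty$ and $f_k(u^k)\ne0$ for infinitely many $k$, then $D_\infty(u,v)\le1$.
\item If $D_j(u,v)>1$, then $f_k(u^k)-f_k(u)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f_k(u^k)\ne0$, then $\sum_{i\le j_k}L_i(u^k,v^k)<1$ and $|z_i(u^k,v^k)|\le3^{-j_k}$ for $i<j_k$. In the situation of (a) we get in the limit $\sum_iL_i(u,v)\le1$ and $z_i(u,v)=0$ for all $i$. This proves (a). It also proves (b) for $j=\infty$, since then $f_k(u^k)=f_k(u)=0$ for large $k$.

Let $j<\infty$. For large $k$ we have $j_k=j$ and $\rho_j(u^k,v^k)=\rho_j(u,v^k)=\rho_j(u,v)$. We may assume that this number is positive. Then $L_j(u,v)<1<D_j(u,v)$, so $z_j(u,v)\ne0$. Both $z_j(u^k,v^k)$ and $z_j(u,v^k)$ converge to this nonzero point, so Lemma \ref{torus}(a) controls the last factor in \eqref{atom}. The middle factor is continuous in $(u,v)$.
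\end{proof}

\subsection{Variation along sequences of points}

\begin{proposition}\label{variation}
Every sequence $(u^k)$ in $K$ has a subsequence along which $\var_kw(u^k)\le24$ for all $w\in W$.
\end{proposition}

\begin{proof}
It suffices to treat atoms, and we may assume that $u^k\to u$. Write $u^k_i=(\xi^k_i,p^k_i)$ and $u_i=(\xi_i,p_i)$.

First fix a level $j$. We claim that every subsequence of $(u^k)$ has a further subsequence along which all atoms of level $j$ have variation at most $15$. We may assume that $p^k_i=p_i$ for all $k$ and all $i\le j$. Then the first factor in \eqref{atom}, evaluated at $u^k$, does not depend on $k$. The middle factor converges uniformly in $v$, so we may arrange that its variation is at most $1$ for all $v$. The last factor equals
\[
H\big(z_j(u,v)+\gamma(\xi^k_j-\xi_j)\big),\qquad\text{where }\gamma=\gamma_j(u,v).
\]
Only finitely many words $\gamma$ occur as $v$ varies. Applying Lemma \ref{torus}(b) for each of them proves the claim.

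By Ramsey's theorem we may assume that one of the following two cases holds.

\smallskip
\textit{Case 1. $D_\infty(u^k,u^l)>2$ whenever $k\ne l$.}

For fixed $k\ne l$, the atoms which are nonzero at both $u^k$ and $u^l$ have bounded levels. Otherwise Lemma \ref{local}(a) would give a point within $D_\infty$-distance $1$ of both. Using this and the claim, we choose inductively $k_1<k_2<\cdots$ and $1=j_0<j_1<\cdots$ such that for every $r\geq1$:
\begin{enumerate}[label=(\roman*),leftmargin=24pt]
\item no atom of level greater than $j_r$ is nonzero at two of the points $u^{k_1},\dots,u^{k_r}$;
\item every atom of level at most $j_r$ has variation at most $15$ along $(u^{k_l})_{l>r}$.
\end{enumerate}
Consider an atom whose level lies in $(j_{r-1},j_r]$. Its variation is at most $2$ along $(u^{k_l})_{l<r}$ and at most $15$ along $(u^{k_l})_{l>r}$. Its total variation is therefore at most $21$.

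\smallskip
\textit{Case 2. $D_\infty(u^k,u^l)\le2$ for all $k,l$.}

By lower semicontinuity $D_\infty(u^k,u)\le2$. Put $a^k_i=L_i(u^k,u)$. Then $\sum_ia^k_i\le2$, and for each $i$ we have $a^k_i=0$ for large $k$. After passing to a subsequence, there are $t\in[0,2]$ and finite intervals $I_1<I_2<\cdots$ such that
\[
\sum_{i\notin I_k}a^k_i\le2^{-k}\qquad\text{and}\qquad\Big|t-\sum_ia^k_i\Big|\le2^{-k}.
\]
Let $f$ be an atom of level $j$ and centre $v$ which is nonzero at some $u^l$. By \eqref{zu}, $z_i(u^k,v)=z_i(u^l,v)$ for all $k$ and all $i\le j$. So $f(u^k)=c\,\rho_j(u^k,v)$, where $|c|\le1$ and $c$ does not depend on $k$. It remains to bound the variation of $\sum_{i\le j}L_i(u^k,v)$.

Put $b_i=L_i(u,v)$. Comparing with $u^l$ we see that $\sum_{i\le j}b_i\le3$. The triangle inequality gives
\[
0\le a^k_i+b_i-L_i(u^k,v)\le2\min\{a^k_i,b_i\}.
\]
Hence, with $\alpha_k=\sum_{i\le j}a^k_i$,
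\[
\sum_{i\le j}L_i(u^k,v)=\sum_{i\le j}b_i+\alpha_k-\beta_k,\qquad 0\le\beta_k\le2^{-k+1}+2\sum_{i\in I_k,\,i\le j}b_i .
\]
Thus $\sum_k\beta_k\le8$ and $\var_k\beta_k\le16$. If $\max I_k\le j$ then $|\alpha_k-t|\le2^{-k+1}$, and if $\min I_k>j$ then $\alpha_k\le2^{-k}$. At most one $k$ satisfies neither condition, and $\alpha_k\in[0,2]$ for all $k$. So $\var_k\alpha_k\le8$, and $\var_kf(u^k)\le24$.
\end{proof}

\subsection{An upper $c_0$ estimate}

We say that a sequence $(g_k)$ in $W$ is \emph{of type} $j<\infty$ if each $g_k$ is an absolutely convex combination of atoms of level $j$. We say that it is \emph{of type} $\infty$ if each $g_k$ is such a combination of atoms of levels at least $j_k$, where $j_k\to\infty$.

\begin{lemma}\label{ball}
Let $(g_k)$ be of type $j\le\infty$ and let $B=B_j(v,2)$ for some $v\in K$. Then a subsequence of $(g_k)$ converges pointwise on $B$. If $g_k\to0$ pointwise, then a subsequence satisfies $\sum_k|g_k|\le3$ on $B$.
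\end{lemma}

\begin{proof}
Let $j<\infty$. The $j$-th coordinate takes only finitely many values on $B$, and the last factor in \eqref{atom} depends on $u$ only through this coordinate. So the atoms of level $j$ form an equicontinuous family on $B$. Both assertions follow from the Arzel\`a--Ascoli theorem.

Let $j=\infty$. For $u\in B$ and $p\ge0$ put $\pi_pu=(u_1,\dots,u_p,v_{p+1},v_{p+2},\dots)$. Each set $\pi_pB$ is finite, and $D_\infty(\pi_pu,u)\to0$ as $p\to\infty$. By Lemma \ref{atoms}(e), a subsequence which converges pointwise on the countable set $\bigcup_p\pi_pB$ converges pointwise on $B$.

If $g_k\to0$ pointwise, we pass to a subsequence and choose $0=p_0<p_1<\cdots$ so that $|g_k|\le2^{-k}$ on $\pi_{p_{k-1}}B$ and $g_k$ depends only on the first $p_k$ coordinates. For $u\in B$, Lemma \ref{atoms}(e) gives
\[
|g_k(u)|=|g_k(\pi_{p_k}u)|\le2^{-k}+\sum_{p_{k-1}<i\le p_k}D_i(u,v).
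\]
Summing over $k$ completes the proof.
\end{proof}

\begin{lemma}\label{pure}
Let $(g_k)$ be of type $j\le\infty$. Then a subsequence of $(g_k)$ converges pointwise on $K$. If $g_k\to0$ pointwise, then for every $m$ there are $k_1<\dots<k_m$ such that $\sum_{r\le m}|g_{k_r}|\le8$ on $K$.
\end{lemma}

\begin{proof}
Write $g_k=\sum_lc_{k,l}f_{k,l}$, where $\sum_l|c_{k,l}|\le1$ and the $f_{k,l}$ are atoms of the prescribed levels, with centres $v^{k,l}$. Passing to a subsequence, we assume that the measures $\nu_k=\sum_l|c_{k,l}|\delta_{v^{k,l}}$ converge weak$^*$ to a measure $\nu$. We claim that
\begin{equation}\label{osc}
\limsup_k|g_k(u^k)-g_k(u)|\le2\nu(B_j(u,1))\qquad\text{whenever }u^k\to u .
\end{equation}
Let $O$ be an open set containing $B_j(u,1)$. By Lemma \ref{local}(b) and the compactness of $K\setminus O$, the contribution of the atoms with centres outside $O$ tends to zero. The other atoms contribute at most $2\nu_k(\overline O)$, and $\limsup_k\nu_k(\overline O)\le\nu(\overline O)$. Taking the infimum over $O$ proves \eqref{osc}. The same argument applies to every subsequence of $(g_k)$.

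For $\eta>0$ let $A_\eta=\{u:\nu(B_j(u,1))>\eta\}$. A maximal family of disjoint balls $B_j(u,1)$ with $u\in A_\eta$ is finite. Hence $A_\eta$ is contained in a finite union $C_\eta$ of $D_j$-balls of radius $2$.

By Lemma \ref{ball} and a diagonal argument, some subsequence converges pointwise on $\bigcup_mC_{1/m}$ and on a countable dense subset of $K$. If $u\notin\bigcup_mC_{1/m}$, then $\nu(B_j(u,1))=0$, and \eqref{osc} shows that $(g_k)$ is equicontinuous at $u$. So the subsequence converges at $u$ as well.

Now assume that $g_k\to0$ pointwise and fix $m$. By Lemma \ref{ball} we may assume that $\sum_k|g_k|\le3$ on $C_{1/m}$. By \eqref{osc} and compactness,
\[
\limsup_k\,\sup_{K\setminus U}|g_k|\le2/m\qquad\text{for every open }U\supset C_{1/m}.
\]
Let $k_1=1$. Having chosen $k_1<\dots<k_r$, consider the open set
\[
U_r=\Big\{u:\sum_{i\le r}|g_{k_i}(u)|<4\Big\}\supset C_{1/m},
\]
and choose $k_{r+1}>k_r$ so that $|g_k|\le3/m$ outside $U_r$ for all $k\ge k_{r+1}$. On $U_m$ the required sum is less than $4$. If $u\notin U_m$, let $r$ be least with $u\notin U_r$. The terms before the $r$-th add up to less than $4$, the $r$-th is at most $1$, and the later ones add up to at most $3$.
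\end{proof}

\begin{proposition}\label{upper}
Let $m\in\N$. Every sequence in $W$ has a pointwise convergent subsequence $(w_k)$ such that
\begin{equation}\label{c0}
\sum_{r=1}^m|w_{k_{2r}}-w_{k_{2r-1}}|\le17\quad\text{on }K,\qquad\text{whenever }k_1<\dots<k_{2m}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that the sequence is of type $j\le\infty$. By Lemma \ref{pure} we may assume that it converges pointwise. For any subsequence $(w'_k)$, the sequence $\frac12(w'_{2k}-w'_{2k-1})$ is pointwise null and of type $j$. By Lemma \ref{pure} again, every subsequence contains a $2m$-tuple which satisfies \eqref{c0} with constant $16$. Ramsey's theorem gives a subsequence all of whose $2m$-tuples do so.

In general write $w_k=\sum_jt_{k,j}w_{k,j}$, where $(t_{k,j})_j$ is a finitely supported probability vector and $(w_{k,j})_k$ is of type $j$. We may assume that $t_{k,j}\to t_j$ for every $j$. Choose $j_k\to\infty$ so slowly that $\sum_{j<j_k}|t_{k,j}-t_j|\to0$. Then
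\[
t_{k,\infty}:=\sum_{j_k\le j<\infty}t_{k,j}\longrightarrow t_\infty:=1-\sum_{j<\infty}t_j .
\]
Moreover $\sum_{j_k\le j<\infty}t_{k,j}w_{k,j}=t_{k,\infty}w_{k,\infty}$ for a sequence $(w_{k,\infty})_k$ of type $\infty$. Therefore
\begin{equation}\label{split}
\Big\|w_k-\sum_{2\le j\le\infty}t_jw_{k,j}\Big\|_\infty\longrightarrow0 .
\end{equation}
By a diagonal argument we may assume that $(w_{k,j})_k$ converges pointwise for every $j\le\infty$. Then so does $(w_k)$.

Choose a finite set $J\subset\{2,3,\dots,\infty\}$ with $\sum_{j\notin J}t_j\le1/(4m)$. Apply the first paragraph to $(w_{k,j})_k$ for each $j\in J$ in turn. Then discard finitely many terms so that the norm in \eqref{split} is at most $1/(4m)$. The sum in \eqref{c0} is now at most $16+\frac12+\frac12$.
\end{proof}

\section{The space $\X$ is HI}\label{shi}

\begin{proposition}\label{ss}
The inclusion of $\X$ into $C(K)$ is strictly singular.
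\end{proposition}

\begin{proof}
Suppose that $\|x\|_\infty\ge c\|x\|$ on an infinite dimensional subspace $Z$ of $\X$, where $0<c\le1$. Choose $y_k\in Z$ with $\|y_k\|<1$ and $\|y_k-y_l\|\ge1/2$ for $k\ne l$. Let $n$ be large, put $m=5^n$, and assume that
\begin{equation}\label{nlarge}
2m8^{-n}\le c/16 .
\end{equation}
Since $y_k\in W_n$, there are $w_k\in W$ with $\|y_k-2^nw_k\|_\infty\le8^{-n}$. Pass to a subsequence given by Proposition \ref{upper} and put
\[
d_k=y_{2k}-y_{2k-1},\qquad g_k=2^n(w_{2k}-w_{2k-1}).
\]
Then $\|d_k-g_k\|_\infty\le2\cdot8^{-n}$, and hence $\|g_k\|_\infty\ge c/4$. Also $g_k\to0$ pointwise, and the sum of any $m$ of the functions $|g_k|$ is at most $17\cdot2^n$.

Choose $u^k\in K$ with $|g_k(u^k)|\ge c/4$. Passing to a subsequence, we assume that $(u^k)$ converges and satisfies the conclusion of Proposition \ref{variation}. The $g_k$ are continuous and tend to zero pointwise, so we may also assume that
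\[
|g_k(u^l)|\le c/(16m)\qquad(k\ne l).
\]
Choose signs $\theta_k$ such that $(-1)^k\theta_kg_k(u^k)>0$, and let $x=\sum_{k\le m}\theta_kd_k\in Z$. By \eqref{nlarge},
\[
\|x\|_\infty\le17\cdot2^n+1\qquad\text{and}\qquad(-1)^lx(u^l)\ge\frac c4-\frac c{16}-\frac c{16}=\frac c8\quad(l\le m).
\]
So the variation of $x$ along $u^1,\dots,u^m$ is at least $(m-1)c/4$.

On the other hand, every element of $W_n$ has variation at most
\[
24\cdot2^n+2m8^{-n}\le24\cdot2^n+1
\]
along these points. Since $\|x\|_n\le\|x\|\le c^{-1}\|x\|_\infty$, we obtain
\[
(5^n-1)\,\frac c4\le\frac{(17\cdot2^n+1)(24\cdot2^n+1)}{c}.
\]
This is false for large $n$.
\end{proof}

The passage from strict singularity to the HI property is the argument of \cite[Section 2]{AF}.

\begin{proposition}\label{hi}
The space $\X$ is HI.
\end{proposition}

\begin{proof}
Let $Z_1,Z_2$ be infinite dimensional closed subspaces of $\X$. By \eqref{PN} and Proposition \ref{ss}, every $P_N$ is strictly singular on $\X$. A gliding hump argument gives normalized vectors $x_{2k-1}\in Z_1$ and $x_{2k}\in Z_2$, and a normalized block sequence $(\tilde x_k)$ in $\widetilde X$, such that $\sum_k\|x_k-\tilde x_k\|<1/4$. Then $(x_k)$ is equivalent to $(\tilde x_k)$, so it spans an HI space by Theorem \ref{AF}. Hence $\dist(S_{Z_1},S_{Z_2})=0$.
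\end{proof}

\section{The superspaces of $\X$}\label{ssuper}

A continuous surjection between compact metric spaces has a Borel right inverse, by the Kuratowski--Ryll-Nardzewski theorem \cite[Theorem 12.13]{Ke}. Applied to the restriction map, this gives the following fact. If $X$ is a subspace of a separable space $Y$, there is a weak$^*$ Borel map
\begin{equation}\label{lift}
\Lambda:B_{X^*}\to B_{Y^*}\qquad\text{with}\qquad\Lambda(x^*)|_X=x^* .
\end{equation}

\begin{proposition}\label{force}
Let $Y$ be a separable Banach space containing $\X$ isometrically. Suppose that there is a bounded sequence of compact operators $S_r:\X\to Y$ such that $S_rx\to x$ for every $x\in\X$. Then $Y$ contains $\ell_1$.
\end{proposition}

\begin{proof}
Assume that $Y$ does not contain $\ell_1$, and let $\lambda=\sup_r\|S_r\|$. The evaluations at points of $K$ have norm at most $3$ on $\X$. So \eqref{lift} gives a weak$^*$ Borel map $\Phi:K\to3B_{Y^*}$ such that $\Phi(u)(x)=x(u)$ for all $x\in\X$.

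We give $\Sigma^\N$ and $\Delta=\{0,1\}^\N$ the uniform product measures. We give $\Omega=K\times\Sigma^\N$ the product of $\mu$ with the first of these. For $\omega=(v,(s_i)_i)\in\Omega$ and $\sigma\in\Delta$ put
\[
u(\omega,\sigma)=(s_i^{\sigma_i}v_i)_i\in K,
\]
and define $h_j(\omega)\in3B_{Y^*}$ by
\[
h_j(\omega)(y)=\int_\Delta(-1)^{\sigma_j}\,\Phi(u(\omega,\sigma))(y)\,d\sigma .
\]
Since $Y$ is separable, $\|h_j(\omega)\|$ is a Borel function of $\omega$.

\smallskip
\textit{Step 1. The numbers $\eta_j=\int_\Omega\|h_j(\omega)\|\,d\omega$ tend to zero.}

By dominated convergence it suffices to show that $\|h_j(\omega)\|\to0$ for each $\omega$. Otherwise there are $\delta>0$ and $y_j\in B_Y$ with $h_j(\omega)(y_j)>\delta$ for infinitely many $j$. By Rosenthal's theorem \cite{R} we may assume that these $y_j$ form a weakly Cauchy sequence. The functions $\sigma\mapsto\Phi(u(\omega,\sigma))(y_j)$ then converge pointwise and boundedly, hence in $L_2(\Delta)$. The functions $(-1)^{\sigma_j}$ are orthonormal, so $h_j(\omega)(y_j)\to0$. This is a contradiction.

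\smallskip
Now fix $n\ge j\ge2$ and one of the operators $S=S_r$. For $\omega=(v,(s_i)_i)$ put
\[
x(\omega)=x^n_{j,v,s_j},\qquad F(\omega,\sigma)=\Phi(u(\omega,\sigma))\big(Sx(\omega)\big).
\]
The function $F$ is bounded and Borel. Let $\E_0$ denote the conditional expectation on $\Omega\times\Delta$ given the event $\{\sigma_j=0\}$.

\smallskip
\textit{Step 2. An upper bound for $\E_0F$.}

Let $\Theta$ be the map of $\Omega\times\Delta$ which replaces
\[
(v_j,s_j,\sigma_j)\qquad\text{with}\qquad(s_jv_j,\,s_j^{-1},\,1-\sigma_j)
\]
and fixes all other coordinates. It is a measure preserving involution. It interchanges the events $\{\sigma_j=0\}$ and $\{\sigma_j=1\}$, and it leaves the point $u(\omega,\sigma)$ unchanged.

By Lemmas \ref{atoms}(b) and \ref{transfer}(a), there are numbers $\e_j\to0$, independent of $n$, such that $\|x+x\circ\Theta\|\le\e_j$ everywhere. Hence $|F+F\circ\Theta|\le3\lambda\e_j$. Since $\|x(\omega)\|\le1$, we get
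\begin{equation}\label{up}
\lambda\eta_j\ge\int_\Omega h_j(\omega)\big(Sx(\omega)\big)\,d\omega=\tfrac12\,\E_0(F-F\circ\Theta)\ge\E_0F-\tfrac32\lambda\e_j .
\end{equation}

\smallskip
\textit{Step 3. A lower bound for $\E_0F$.}

When $\sigma_j=0$, the point $u=u(\omega,\sigma)$ does not depend on $s_j$. Averaging over $s_j$ first and using Lemma \ref{atoms}(a), we obtain
\[
4\,\E_0F=\E_0\,\Phi(u)(Se^j_{j,v})-\E_0\,\Phi(u)(Se^n_{j,v}).
\]
By Lemma \ref{atoms}(c), $\Phi(u)(e^j_{j,v})=e^j_{j,v}(u)\ge1/2$. Therefore
\begin{equation}\label{low}
4\,\E_0F\ge\frac12-3\sup_{v\in K}\|Se^j_{j,v}-e^j_{j,v}\|-3\int_K\|Se^n_{j,v}\|\,d\mu(v).
\end{equation}

We now choose $S$ and $n$ for the given $j$. The set $\{e^j_{j,v}:v\in K\}$ is compact in $\X$ by Lemma \ref{transfer}(a). So for a suitable $S=S_r$ the supremum in \eqref{low} is at most $1/24$. By Lemma \ref{transfer}(b), we can then choose $n$ so that the integral in \eqref{low} is at most $1/24$. Thus $\E_0F\ge1/16$, and \eqref{up} gives
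\[
\frac1{16}\le\lambda\Big(\eta_j+\frac32\e_j\Big)\qquad\text{for every }j\ge2 .
\]
The right-hand side tends to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\X$ is separable, and it is HI by Proposition \ref{hi}. Let $Y$ have the bounded compact approximation property and contain an isomorphic copy of $\X$. After an equivalent renorming of $Y$ the copy is isometric. Since $\X$ is separable, there is a bounded sequence of compact operators $S_r$ on $Y$ with $S_rx\to x$ for all $x\in\X$. The closed linear span of $\X\cup\bigcup_rS_r(\X)$ is separable, so it contains $\ell_1$ by Proposition \ref{force}. The last assertion follows because an HI space does not contain $\ell_1$.
\end{proof}

\section{Spaces without singular extensions}\label{ssing}

This section is independent of the construction of $\X$. If a separable space $X$ has a singular extension, then it has a separable one, obtained by passing to a subspace. We denote the quotient map onto $Y/X$ by $Q$.

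\begin{lemma}\label{fredholm}
Let $Y$ be a singular extension of $X$. Let $T$ be an operator from $Y$ into a Banach space whose restriction to $X$ is an isomorphism. Then $T$ has finite dimensional kernel and closed range.
\end{lemma}

\begin{proof}
Let $\|Tx\|\ge c\|x\|$ on $X$, where $c>0$. If the conclusion fails, there is an infinite dimensional subspace $Y_0$ with $\|T|_{Y_0}\|\le c/2$ \cite[Proposition 2.c.4]{LT}. For $y\in S_{Y_0}$ and $x\in X$ we have
\[
c(1-\|y-x\|)\le\|Tx\|\le c/2+\|T\|\,\|y-x\| .
\]
So $Q$ is an isomorphism on $Y_0$, a contradiction.
\end{proof}

\begin{lemma}\label{stab}
Let $A=\prod_iA_i$ be a countable product of nonempty finite sets. Let $f_n:A\to\R$ be Borel functions such that $f_n(\alpha)-f_n(\beta)\to0$ whenever $\alpha$ and $\beta$ differ in finitely many coordinates. Then there are $\tau\in A$, a partition of $\N$ into finite intervals $I_1<I_2<\cdots$, and integers $n_1<n_2<\cdots$ with the following property. For $\kappa\in\{0,1\}$ let
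\[
A^\kappa=\{\alpha\in A:\alpha=\tau\text{ on }I_l\text{ whenever }l\not\equiv\kappa\ (\mathrm{mod}\ 2)\}.
\]
If $k\ge1$ and $\alpha,\beta\in A^\kappa$ agree on $I_{2k+\kappa}$, then $|f_{n_{2k}}(\alpha)-f_{n_{2k}}(\beta)|\le4^{1-k}$.
\end{lemma}

\begin{proof}
There is a dense $G_\delta$ set $A'\subset A$ such that every $f_n|_{A'}$ is continuous. We may assume that $A'$ is invariant under changes of finitely many coordinates. Write $A'=\bigcap_lU_l$, where the $U_l$ are open and decreasing.

Put $n_0=0$. We choose $I_l$, $\tau|_{I_l}$ and $n_l$ inductively. We require that every point which agrees with $\tau$ on $I_l$ lies in $U_l$. We also require the following for all $\alpha,\beta\in A'$ which agree with $\tau$ on $I_l$.
\begin{enumerate}[label=(\roman*),leftmargin=24pt]
\item If $\alpha,\beta$ agree after $I_l$, then $|f_n(\alpha)-f_n(\beta)|\le2^{-l}$ for all $n\ge n_l$.
\item If $\alpha,\beta$ agree before $I_l$, then $|f_n(\alpha)-f_n(\beta)|\le2^{-l}$ for all $n\le n_{l-1}$.
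\end{enumerate}

Suppose that the intervals chosen so far cover $[1,p]$. Let $C_N$ be the set of all $\alpha\in A'$ such that $|f_n(\beta)-f_n(\beta')|\le2^{-l}$ for all $n\ge N$ and all $\beta,\beta'$ which agree with $\alpha$ after $p$. These sets are closed in $A'$, they increase, and they cover $A'$. They are also invariant under changes of the first $p$ coordinates. By Baire's theorem there are $n_l>n_{l-1}$ and a word on a nonempty interval $(p,q]$ such that $C_{n_l}$ contains every point of $A'$ which agrees with this word. This secures (i).

We now prolong the word finitely many times, once for each pattern on $[1,p]$. At each of these steps we make the cylinder given by the pattern and the word so small that it lies in $U_l$, and that each $f_n$ with $n\le n_{l-1}$ oscillates by at most $2^{-l}$ on its intersection with $A'$. The final word is $\tau|_{I_l}$. This secures the other requirements and completes the induction.

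It follows that $A^0\cup A^1\subset A'$. Let $l=2k+\kappa$ and let $\alpha,\beta\in A^\kappa$ agree on $I_l$. Both agree with $\tau$ on $I_{l-1}$ and on $I_{l+1}$. Let $\alpha'\in A^\kappa$ equal $\beta$ before $I_{l-1}$ and $\alpha$ elsewhere. Since $n_{l-1}\le n_{2k}\le n_l$, we may apply (i) for $l-1$ to the pair $\alpha,\alpha'$, and (ii) for $l+1$ to the pair $\alpha',\beta$. This gives the bound $2^{-l+1}+2^{-l-1}\le4^{1-k}$.
\end{proof}

\begin{proposition}\label{l1}
If the spaces $E_i$ are finite dimensional, then $X=(\sum_i\oplus E_i)_{\ell_1}$ has no singular extension.
\end{proposition}

\begin{proof}
Suppose that $Y$ is a separable singular extension of $X$. By the lifting property of $\ell_1$, the quotient $Y/X$ does not contain $\ell_1$. Choose finite symmetric sets $A_i\subset B_{E_i^*}$ such that $\|x\|\le2\max\{x^*(x):x^*\in A_i\}$ for $x\in E_i$. We regard $A=\prod_iA_i$ as a weak$^*$ compact subset of $B_{X^*}$, and we take $\Lambda$ as in \eqref{lift}.

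There are only countably many finitely supported functionals of the form $\alpha-\beta$ with $\alpha,\beta\in A$. Fix an extension of each to $Y$. Take a bounded sequence in $Y$ whose image under $Q$ is $1$-separated. Pass to a subsequence whose image is weakly Cauchy and on which all the fixed extensions converge. Taking successive differences, we obtain a bounded sequence $(y_n)$ such that $\|Qy_n\|\ge1$, $Qy_n\to0$ weakly, and each fixed extension tends to zero on $(y_n)$.

Two extensions of the same functional differ by an element of $X^\perp$, and such an element also tends to zero on $(y_n)$. So Lemma \ref{stab} applies to $f_n(\alpha)=\Lambda(\alpha)(y_n)$. With its notation, for $\kappa\in\{0,1\}$ there are functions $g^\kappa_k$ on the finite sets $\prod_{i\in I_{2k+\kappa}}A_i$ such that
\begin{equation}\label{finite}
\sup_{\alpha\in A^\kappa}\big|f_{n_{2k}}(\alpha)-g^\kappa_k(\alpha|_{I_{2k+\kappa}})\big|\longrightarrow0 .
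\end{equation}
Let $X^\kappa_k$ be the space of vectors of $X$ supported in $I_{2k+\kappa}$, regarded as functions on the same finite set. We claim that the uniform distance from $g^\kappa_k$ to $\R+X^\kappa_k$ tends to zero.

Suppose that this distance exceeds some $\delta>0$ for all $k$ in an infinite set $M$. For $k\in M$ the Hahn--Banach theorem gives probability measures $\nu_k^+$ and $\nu_k^-$ which agree on $X^\kappa_k$ and satisfy $\int g^\kappa_k\,d(\nu_k^+-\nu_k^-)>\delta$. Let $\nu^\pm$ be the product of the measures $\nu_k^\pm$, $k\in M$, and of the point masses at $\tau_i$ in the remaining coordinates. Both $\nu^+$ and $\nu^-$ are carried by $A^\kappa$, and they agree on $X$. Hence the functional
\[
y^*(y)=\int_A\Lambda(\alpha)(y)\,d(\nu^+-\nu^-)(\alpha)
\]
belongs to $X^\perp$. By \eqref{finite}, $y^*(y_{n_{2k}})>\delta/2$ for large $k\in M$. This contradicts the fact that $(Qy_n)$ is weakly null, and proves the claim.

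Define a bounded operator $T:Y\to\ell_\infty\big((A^0\times A^0)\cup(A^1\times A^1)\big)$ by
\[
(Ty)(\alpha,\beta)=\Lambda(\alpha)(y)-\Lambda(\beta)(y).
\]
Every coordinate is unrestricted in one of the sets $A^0,A^1$, so $\|Tx\|\ge\|x\|/2$ for $x\in X$. By the claim there are $x^\kappa_k\in X^\kappa_k$ such that the oscillation of $f_{n_{2k}}-x^\kappa_k$ on $A^\kappa$ tends to zero. Since $x^\kappa_k$ is constant on $A^{1-\kappa}$, we get
\[
T(y_{n_{2k}}-x^0_k-x^1_k)\longrightarrow0 .
\]
By Lemma \ref{fredholm}, the distance from $Qy_{n_{2k}}$ to the finite dimensional space $Q(\ker T)$ tends to zero. This is impossible for a weakly null sequence of vectors of norm at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Suppose that $Y$ is a separable singular extension of $E$. By Sobczyk's theorem the inclusion of $E$ into $c_0$ extends to $Y$. By Lemma \ref{fredholm}, $Y$ is then isomorphic to a subspace of $c_0$. In particular $Y^*$ is separable, so there is a weakly null sequence $(y_n)$ in $Y$ with $\|Qy_n\|\ge1$. After passing to a subsequence, $(y_n)$ is equivalent to the basis of $c_0$ and $(Qy_n)$ is basic. Then $Q$ is an isomorphism on the span of $(y_n)$, a contradiction.

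For $E^*$ we use a three space argument. Suppose that $X_0\subset X$ and that neither $X_0$ nor $X/X_0$ has a singular extension. Let $Y\supset X$ with $\dim Y/X=\infty$. There is an infinite dimensional closed subspace $V/X_0$ of $Y/X_0$ on which the quotient map onto $Y/X$ is an isomorphism. There is also an infinite dimensional subspace of $V$ on which the quotient map onto $V/X_0$ is an isomorphism. On the latter subspace $Q$ is an isomorphism. So $X$ has no singular extension.

By a theorem of Johnson and Zippin (\cite{JZ}; see also \cite[Theorems 1.g.2, 2.d.1 and 2.f.6]{LT}), $E$ has a subspace $E_0$ such that $E_0$ and $E/E_0$ are both isomorphic to $c_0$-sums of finite dimensional spaces. Proposition \ref{l1} therefore applies to $E_0^\perp=(E/E_0)^*$ and to $E^*/E_0^\perp=E_0^*$. Hence $E^*$ has no singular extension.
\end{proof}

\section{Final discussion}

The space $\ell_1$ in Theorem \ref{main} is optimal in the following sense. J. Bourgain and G. Pisier \cite{BP} embed every separable space $X$ into a separable $\mc L_\infty$ space $Y$ such that $Y/X$ has the Schur property. This space $Y$ has a basis \cite{JRZ}. Each of its infinite dimensional closed subspaces contains either $\ell_1$ or a copy of an infinite dimensional subspace of $X$.

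By Zippin's theorem, $\X^*$ is nonseparable, and the obstruction found here cannot occur for a space with separable dual. This leaves the following form of Pe\l czy\'nski's question.

\begin{problem}
Does every HI space with separable dual embed into an HI space with a Schauder basis? Is this true at least for reflexive HI spaces?
\end{problem}

We have not settled the HI extension problem \cite[Problem 1]{AMM}. Theorem \ref{second} shows that it cannot be solved through a positive answer to Johnson's question in its original form. However, every infinite dimensional space covered by that theorem contains $c_0$ or $\ell_1$. A positive answer to the following would give an HI extension of every separable HI space.

\begin{problem}
Does every infinite dimensional separable Banach space containing neither $c_0$ nor $\ell_1$ have a singular extension?
\end{problem}

\end{document}
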